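\documentclass[fleqn,12pt]{article}
\usepackage{natbib}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{{\cal I}}
\newcommand{\J}{{\cal J}}
\newcommand{\F}{{\cal F}}
\newcommand{\En}{{\cal E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\begin{document}

\title{The Increase Times of L\'{e}vy Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit necessary and sufficient condition for a real L\'{e}vy process to have increase times. The condition is an integral test, which can be stated in terms of either the characteristic exponent or the probabilities that the process is positive at small times. It requires no assumptions on the L\'{e}vy measure. We derive it from a capacity criterion that decides which compact sets of times can contain an increase time. We also compute the Hausdorff dimension of the set of increase times. We illustrate the test by finding how much asymmetry is needed to make a symmetric stable process increase.
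\end{abstract}

\section{Introduction}

An increase time of a path is a time at which the path is at least as high as it was just before and at most as high as it will be just after. \citet{dek} proved that Brownian motion has no such times. Other L\'{e}vy processes may have them, even if their paths have unbounded variation. \citet{b91,b94,b95} decided the matter for processes without positive jumps, for strictly stable processes, and for processes that creep downwards. \citet{doney} and \citet{fourati} found general criteria in terms of the distributions of the supremum and the infimum at an independent exponential time. These distributions are rarely available in closed form. This left open the problem of deciding increase directly from the characteristics of the process, as can be done for the regularity of half-lines \citep{b97} and for creeping \citep{vigon}.

This paper solves that problem. Let $X$ be any real L\'{e}vy process that is not compound Poisson, with $\E[\exp(\ii\xi X_t)]=\exp[-t\Psi(\xi)]$. Let $\lambda(q)$ be the smallest $\xi>0$ such that $|\Psi(\xi)|=q$. We show that $X$ has increase times if and only if
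\begin{equation}
\label{eq:testPsi}
\int_1^\infty\exp\left\{\frac{2}{\pi}\int_{\lambda(1)}^{\lambda(q)}\arg\Psi(\xi)\,\frac{d\xi}{\xi}\right\}\frac{dq}{q}<\infty.
\end{equation}
With $\rho(t)\equiv\Pr(X_t>0)$, an equivalent condition is
\begin{equation}
\label{eq:testrho}
\int_0^1\exp\left\{\int_t^1\left[1-2\rho(s)\right]\frac{ds}{s}\right\}\frac{dt}{t}<\infty.
\end{equation}

We obtain these tests from a finer result on where the increase times can lie. A compact set of times contains an increase time with positive probability if and only if it has positive capacity for a kernel that is explicit in $\rho$. The underlying estimate is two-sided, and its constants do not depend on the process. It also yields the Hausdorff dimension of the set of increase times.

\citet{doney} gave an involved necessary and sufficient condition for increase, and a simpler one that he proved sufficient in general. \citet{fourati} confirmed a conjecture of Bertoin by showing that increase is equivalent to the convergence of an integral $\int_{0+}G(dx)/H(x)$, formed from the distribution functions of the two extremes at an exponential time. Our tests are necessarily equivalent to theirs, but our proofs do not use their results. \citet{marsalle} studied Hausdorff measures and capacities for the increase times of stable processes. To our knowledge, the tests \eqref{eq:testPsi} and \eqref{eq:testrho}, the capacity criterion, and the dimension formula are new for general L\'{e}vy processes.

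\citet{peres} is closest in method. He used the correlation inequality of \citet{harris} to bound the probability that a random walk has a point of increase in terms of its probabilities of staying positive. We take this use of Harris's inequality from him, and our kernel is a continuous-time counterpart of the squared probabilities in his bounds. As in \citet{bpp}, we bound a capacity from below using the distribution of a first hitting time. The first increase time is not a stopping time, and we handle this by following the current candidate for it, in the spirit of \citet{burdzy}.

We proceed as follows. Section \ref{s:setup} sets up the problem, disposes of the irregular cases, and analyzes survival probabilities. Section \ref{s:capacity} proves the capacity estimate, the test \eqref{eq:testrho}, and the dimension formula. Section \ref{s:exponent} expresses the kernel in terms of $\Psi$ and proves \eqref{eq:testPsi}. Section \ref{s:examples} gives examples and Section \ref{s:concl} concludes.

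\section{Increase Times}
\label{s:setup}

\subsection{Specification}

Let $X$ be a real L\'{e}vy process whose paths are right-continuous with left limits, defined on a complete probability space. We extend it to negative times so that its increments are stationary and independent on all of $\R$. Its characteristic exponent is
\[
\Psi(\xi)=-\ii\mu\xi+\frac{\sigma^2}{2}\xi^2+\int\left(1-\e^{\ii\xi x}+\ii\xi x\mathbf{1}_{\{|x|<1\}}\right)\Pi(dx).
\]
Because $\Re\,\Psi\geq0$, we can take $\arg\Psi\in[-\pi/2,\pi/2]$, with $\arg0\equiv0$.

\begin{definition}
A time $t>0$ is an {\em increase time} if, for some $\delta>0$, $X_s\leq X_t\leq X_u$ for all $s\in[t-\delta,t]$ and $u\in[t,t+\delta]$. The set of increase times is $\I$.
\end{definition}

\noindent Compound Poisson processes, including the zero process, are piecewise constant and trivially have increase times. We exclude them throughout. Then, $\Psi$ is unbounded and $\Pr(X_t=0)=0$ for almost all $t$ \citep[Chapter I]{b96}. In particular, $\Pr(X_t<0)=1-\rho(t)$ for almost all $t>0$, and $X$ almost surely has no interval of constancy.

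Our results are stated in terms of the kernel
\begin{equation}
\label{eq:k}
k(t)\equiv\exp\left\{2\int_{\min\{t,1\}}^1\left[1-\rho(s)\right]\frac{ds}{s}\right\},\qquad t\geq0.
\end{equation}
It is nonincreasing, may be infinite at $0$, and satisfies $1\leq k(t/2)\leq4k(t)$. Condition \eqref{eq:testrho} says that $\int_0^1k(t)dt<\infty$. The {\em energy} of a probability measure $\nu$ for a kernel $g$ is $\En_g(\nu)\equiv\iint g(|t-s|)\nu(ds)\nu(dt)$. The {\em capacity} of a nonempty compact set $E$ is $\Cp(E)\equiv\sup_\nu1/\En_k(\nu)$, with the supremum taken over the probability measures on $E$.

We write $c$ and $C$ for positive and finite absolute constants, which may change from line to line, and $a\asymp b$ if $cb\leq a\leq Cb$.

\subsection{Regularity}

By the criterion of \citet{rogozin}, $\inf\{t>0:X_t>0\}$ is almost surely zero if $\int_0^1\rho(t)dt/t=\infty$ and almost surely positive otherwise \citep[Section 47]{sato}. The same applies to $-X$. If either of the two integrals converges, $\I$ is easy to describe. We record this well-known observation for completeness.

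\begin{lemma}[{\bf Irregular Cases}]
\label{lemma:irregular}
If $\int_0^1[1-\rho(t)]dt/t<\infty$, then $k$ is bounded and $\Pr(t\in\I)=1$ for each $t>0$. If $\int_0^1\rho(t)dt/t<\infty$, then $\int_0^1k(t)dt=\infty$ and $\I=\emptyset$ almost surely.
\end{lemma}
\begin{proof}
The claims about $k$ follow from \eqref{eq:k}. In the first case, $X_u\geq0$ for all small $u>0$, almost surely. For fixed $t$, the same is then true of $X_{t+u}-X_t$ and $X_t-X_{t-u}$.

In the second case, fix a rational $a$ and let $T_0\equiv a$ and $T_{j+1}\equiv\inf\{s>T_j:X_s>X_{T_j}\}$. As long as these times are finite, their increments are independent, identically distributed, and positive. So, $T_j\rightarrow\infty$ almost surely. Suppose that $t\in\I$, with $a\in(t-\delta,t)$, and take $j$ such that $T_j\leq t<T_{j+1}$. Then $X_u\leq X_{T_j}\leq X_t\leq X_u$ for $t\leq u<\min\{t+\delta,T_{j+1}\}$. This gives an interval of constancy, which has probability zero.
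\end{proof}

\noindent The substance of the problem lies in the remaining case, which we maintain in the rest of this section.

\begin{assumption}[{\bf Regularity of Both Half-Lines}]
\label{ass:reg}
$\int_0^1\rho(t)dt/t=\int_0^1[1-\rho(t)]dt/t=\infty$.
\end{assumption}

\subsection{Localization}

We replace the unspecified window $\delta$ by a random one. Let $\Gamma$ be a unit rate Poisson point process on $\R$, independent of $X$. We treat its points as upward jumps of infinite size. That is, for $s\leq t$, we let
\[
D(s,t)\equiv\begin{cases}X_t-X_s&\text{if }\Gamma\cap(s,t]=\emptyset,\\ \infty&\text{otherwise.}\end{cases}
\]
These increments are additive, stationary, independent over disjoint intervals, and right-continuous in both arguments. Their finite-dimensional distributions are invariant under time reversal. For $\eps\geq0$, define
\[
\J_\eps\equiv\left\{t\in\R: D(s,t)\geq-\eps\text{ for all }s\leq t\text{ and }D(t,u)\geq-\eps\text{ for all }u\geq t\right\}.
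\]
We write $\J\equiv\J_0$, and $\J^{(1)},\J^{(2)},\ldots$ for the versions of $\J$ built from the same $X$ and independent copies of $\Gamma$.\footnote{Events such as $\{\J\cap E\neq\emptyset\}$, and the first points of such sets, are measurable by the measurable projection theorem. All $\sigma$-fields below are completed.}

\begin{lemma}[{\bf Localization}]
\label{lemma:local}
Under Assumption \ref{ass:reg}, $\Pr(t\in\J)=0$ for each $t$. Almost surely, $\J=\bigcap_{\eps>0}\overline{\J_\eps}$ and $\I=(0,\infty)\cap\bigcup_n\J^{(n)}$.
\end{lemma}
\begin{proof}
Rogozin's criterion gives the first claim. Call $\tau$ a jump time if $X$ jumps at $\tau$ or $\tau\in\Gamma$. By the same criterion and the strong Markov property, almost surely every jump time $\tau$ has $D(\tau,u)<0$ for some $u>\tau$. By time reversal, it also has $D(s,\tau-)<0$ for some $s<\tau$.

Let $t_n\in\J_{1/n}$ converge to $t$. If $t_n\geq t$ infinitely often, right continuity gives $t\in\J$. Otherwise, $D(s,t-)\geq0$ for all $s<t$. Then, $t$ is not a jump time, and we can again pass to the limit to find that $t\in\J$. This proves the second claim.

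Because $\J$ contains no jump times, $D$ agrees with the increments of $X$ near each of its points. So, $\J\cap(0,\infty)\subseteq\I$. Conversely, almost surely, every two open intervals with rational endpoints are both met by some copy of $\Gamma$. If $t\in\I$ and the $n$th copy meets $(t-\delta,t)$ and $(t,t+\delta)$, then $t\in\J^{(n)}$.
\end{proof}

\subsection{Survival Probabilities}

For $\eps\geq0$ and $u>0$, let
\[
\begin{split}
p_\eps(u)&\equiv\Pr\left[D(0,v)\geq-\eps\text{ for all }v\in[0,u]\right]\text{ and}\\
p^+_\eps(u)&\equiv\Pr\left[D(0,v)\geq-\eps\text{ for all }v\in[0,u],\ D(0,u)\geq\eps\right].
\end{split}
\]
Write $w_\eps\equiv\lim_{u\rightarrow\infty}p_\eps(u)$. Time reversal gives $\Pr(t\in\J_\eps)=w_\eps^2$. Under Assumption \ref{ass:reg}, $p_\eps(u)\downarrow p_0(u)=0$ as $\eps\downarrow0$. For $\eps>0$, we have $w_\eps>0$ and set $m_\eps(u)\equiv p_\eps(u)/w_\eps$. This function is nonincreasing and at least $1$. For any $g\geq0$, we denote its running average with $\overline g(r)\equiv r^{-1}\int_0^rg(u)du$.

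\begin{lemma}[{\bf Survival}]
\label{lemma:survival}
Under Assumption \ref{ass:reg}, there is a nonincreasing $g:(0,\infty)\rightarrow[1,\infty)$ such that the following hold.
\begin{enumerate}
\item[(i)] $m_\eps(u)^2\leq Ck(u)$ and $k(u)\leq C\overline g(u)^2$ for all $\eps,u>0$.
\item[(ii)] For each $a\in(0,1)$, there is an $\eps>0$ such that $p_x(u)\geq\frac12w_xg(u)$ and $p^+_\eps(u)\geq\frac12w_\eps g(u)$ for all $x\in[0,\eps]$ and $u\in[a,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $-Z_q$ be the infimum of $X$ between time $0$ and an independent exponential time with rate $q$. The Wiener--Hopf factorization \citep[Chapter VI, Theorem 5]{b96} states that
\[
\E\left[\exp(-\theta Z_q)\right]=\exp\left\{\int_0^\infty\E\left[\e^{\theta X_t}-1;X_t<0\right]\e^{-qt}\frac{dt}{t}\right\},\qquad\theta\geq0.
\]
It follows that $Z_1$ is distributed as $Z_{1+q}+Y$, with $Y\geq0$ an independent compound Poisson variable. Here, $\Pr(Y=0)=1/\varphi(1+q)$, where
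\[
\varphi(q)\equiv\exp\left\{\int_0^\infty\left(\e^{-t}-\e^{-qt}\right)\left[1-\rho(t)\right]\frac{dt}{t}\right\}.
\]
So, $\Pr(Z_1\leq\eps)/\Pr(Z_{1+q}\leq\eps)$ lies between $\Pr(Y=0)$ and $\Pr(Y\leq\eps)$. Because $w_\eps=\Pr(Z_1\leq\eps)$ and $q\int_0^\infty\e^{-qu}p_\eps(u)du=\Pr(Z_{1+q}\leq\eps)$, we conclude that
\begin{equation}
\label{eq:laplace}
q\int_0^\infty\e^{-qu}m_\eps(u)du\leq\varphi(1+q),\text{ with equality in the limit as }\eps\downarrow0.
\end{equation}
The integral $\int_0^\infty|\e^{-qt}-\mathbf{1}_{\{t\leq1/q\}}|dt/t$ is finite and does not depend on $q$. Hence, $\varphi(q)^2\asymp k(1/q)$ for $q\geq1$, and $\varphi(1+1/r)^2\asymp k(r)$ for all $r>0$. Taking $q=1/r$ in \eqref{eq:laplace} gives
\begin{equation}
\label{eq:ui}
r\,m_\eps(r)\leq\int_0^rm_\eps(u)du\leq Cr\sqrt{k(r)},
\end{equation}
which proves the first bound in (i).

By Helly's theorem, every sequence $\eps_n\downarrow0$ has a subsequence along which $m_{\eps_n}$ converges to a nonincreasing $M\geq1$ at all continuity points of $M$. By Assumption \ref{ass:reg}, $r\sqrt{k(r)}=\exp\{-\int_r^1\rho(s)ds/s\}\rightarrow0$ as $r\downarrow0$. So, \eqref{eq:ui} allows us to pass to the limit under the integral in \eqref{eq:laplace}, and $q\int_0^\infty\e^{-qu}M(u)du=\varphi(1+q)$ for all $q>0$. This determines $M$ at its continuity points, so that $m_\eps\rightarrow M$ there as $\eps\downarrow0$. It also gives $\varphi(1+1/r)\leq\overline M(r)+M(r)\leq2\overline M(r)$. Let $g(u)\equiv M(3u)$. Then $\overline g\geq\overline M/3$, and the second bound in (i) follows.

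For (ii), choose finitely many continuity points of $M$ such that each interval $[2u,3u]$, $u\in[a,1]$, contains one. Monotonicity then gives $m_x(u)\geq m_x(2u)\geq\frac34g(u)$ for all $u\in[a,1]$ and all sufficiently small $x>0$. This proves the first inequality, which is trivial for $x=0$. Next, distinguishing between $D(0,u)\geq\eps$ and $D(0,u)<\eps$ gives $p_\eps(2u)\leq p^+_\eps(u)+p_\eps(u)p_{2\eps}(u)$. Therefore, for small $\eps$ and $u\in[a,1]$,
\[
p^+_\eps(u)/w_\eps\geq\tfrac34g(u)-C\sqrt{k(a)}\,p_{2\eps}(a).
\]
The last term vanishes as $\eps\downarrow0$ and $g\geq1$, so the second inequality follows.
\end{proof}

\section{Capacity and Existence}
\label{s:capacity}

\subsection{Energy}

Lemma \ref{lemma:survival} bounds $k$ by the running average of $g$, not by $g$ itself. The next lemma shows that this distinction does not matter for energies. This is why we need no regular variation or scaling conditions.

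\begin{lemma}[{\bf Energy Comparison}]
\label{lemma:energy}
Let $\nu$ be a probability measure on $[0,1]$. Then, $\En_k(\nu)\geq\frac15\int_0^1k(t)dt$. If $\nu$ has no atoms and $g\geq0$ is nonincreasing, then $\En_{\overline g^2}(\nu)\leq40\,\En_{g^2}(\nu)$.
\end{lemma}
\begin{proof}
Let $V(r)\equiv(\nu\otimes\nu)\{|t-s|\leq r\}$ and, for given $r>0$, $a_i\equiv\nu([ir,(i+1)r))$. For $L\geq1$,
\begin{equation}
\label{eq:V}
V(Lr)\leq\sum_{|i-j|\leq L+1}a_ia_j\leq(2L+3)\sum_ia_i^2\leq5LV(r).
\end{equation}
In particular, $V(r)\geq r/5$ for $r\leq1$. Integrating over the level sets of the nonincreasing function $k$ gives the first claim.

If $\nu$ has no atoms, then $V$ is continuous and $V(0)=0$. The function $\widetilde V(r)\equiv\inf_{s>0}V(s)(1+r/s)$ is concave and nondecreasing. By \eqref{eq:V}, $V/5\leq\widetilde V\leq2V$. So, $\widetilde V(r)=\int_0^r\omega(u)du$ for some nonincreasing $\omega\geq0$, and
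\[
\tfrac15\En_f(\nu)\leq\int_0^\infty f(u)\omega(u)du\leq2\En_f(\nu)
\]
for every nonincreasing $f\geq0$. Hardy's inequality states that $\int_0^R\overline g^2\leq4\int_0^Rg^2$ for all $R\in(0,\infty]$. Integrating it over the level sets of $\omega$ gives $\int\overline g^2\omega\leq4\int g^2\omega$. Now take $f=\overline g^2$ and $f=g^2$.
\end{proof}

\subsection{Hitting Probabilities}

\begin{theorem}[{\bf Capacity Estimate}]
\label{th:capacity}
If Assumption \ref{ass:reg} holds, then $\Pr(\J\cap E\neq\emptyset)\asymp\Cp(E)$ for every nonempty compact $E\subseteq[0,1]$.
\end{theorem}
\begin{proof}
We start with the lower bound, which uses the second moment method. Let $s<t$. Cutting the line at $s$, $(s+t)/2$, and $t$, and using independence, time reversal, and Lemma \ref{lemma:survival}(i), gives
\begin{equation}
\label{eq:twopoint}
\Pr(s,t\in\J_\eps)\leq w_\eps^2\,p_\eps\left(\frac{t-s}{2}\right)^2\leq Cw_\eps^4\,k(t-s),\qquad\eps>0.
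\end{equation}
Let $\nu$ be a probability measure on $E$ with $\En_k(\nu)<\infty$. It has no atoms, because $k(0)=\infty$. So, $w_\eps^{-2}\nu(\J_\eps)$ has mean $1$ and second moment at most $C\En_k(\nu)$. By the Cauchy--Schwarz inequality, $\Pr(\J_\eps\cap E\neq\emptyset)\geq c/\En_k(\nu)$. Letting $\eps\downarrow0$, and using compactness and Lemma \ref{lemma:local}, gives $\Pr(\J\cap E\neq\emptyset)\geq c\Cp(E)$.

For the upper bound, let $T\equiv\min(\J\cap E)$, with $\min\emptyset\equiv\infty$. We will show that
\begin{equation}
\label{eq:key}
\E\left[g(t-T)^2;T<t\right]\leq4\qquad\text{for all }t\in[0,1],
\end{equation}
with $g$ as in Lemma \ref{lemma:survival}. Let $\F_s$ be generated by the increments $D$ up to time $s$. Let $U_s$ be the smallest $r\in E\cap(-\infty,s]$ such that
\[
D(v,r)\geq0\text{ for all }v\leq r\qquad\text{and}\qquad D(r,u)\geq0\text{ for all }u\in[r,s],
\]
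with $U_s\equiv\infty$ if there is no such $r$. The set of these $r$ is almost surely closed, by the argument in the proof of Lemma \ref{lemma:local}, and $U_s$ is $\F_s$-measurable. We claim that
\begin{equation}
\label{eq:candidate}
\{T\leq s\}=\{U_s\leq s,\ D(U_s,u)\geq0\text{ for all }u\geq s\},\text{ and }T=U_s\text{ on this event.}
\end{equation}
Indeed, on the event on the right, $U_s\in\J\cap E$, so that $T\leq U_s\leq s$. Conversely, if $T\leq s$, then $U_s\leq T$ and $D(U_s,u)=D(U_s,T)+D(T,u)\geq0$ for all $u\geq s$.

Now fix $t\in[0,1]$ and $a\in(0,1)$, and take $\eps$ from Lemma \ref{lemma:survival}(ii). Let $\eta>0$ and consider a grid point $s\in\{0,\eta,2\eta,\ldots\}$ with $s\leq t-a$. Define the event
\[
H_s\equiv\left\{s-\eta<U_s\leq s,\ D(U_s,v)\leq\eps\text{ for all }v\in[U_s,s]\right\}\in\F_s.
\]
On $H_s$, we have $x\equiv D(U_s,s)\in[0,\eps]$ and $D(v,s)\geq-\eps$ for all $v\leq s$. Moreover, by \eqref{eq:candidate}, $\Pr(T\leq s|\F_s)=w_x$ on $H_s$. Consider the events
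\[
\begin{split}
B_1&\equiv\{D(s,u)\geq-x\text{ for all }u\in[s,t]\},\\
B_2&\equiv\{D(v,t)\geq-\eps\text{ for all }v\in[s,t],\ D(s,t)\geq\eps\},\text{ and}\\
B_3&\equiv\{D(t,u)\geq-\eps\text{ for all }u\geq t\}.
\end{split}
\]
On $H_s\cap B_1\cap B_2\cap B_3$, we have $D(v,t)\geq0$ for all $v\leq s$, so that $t\in\J_\eps$. We also have $D(s,u)\geq-x$ for all $u\geq s$, so that $T\in(s-\eta,s]$ by \eqref{eq:candidate}. In particular, these intersections are disjoint across grid points $s$.

Given $\F_s$, the level $x$ is fixed and $B_3$ is independent of $B_1\cap B_2$. By right continuity, $B_1$ and $B_2$ are the decreasing limits of their analogs on the dyadic partitions of $[s,t]$. These analogs are increasing events in finitely many independent increments. Harris's inequality states that such events are nonnegatively correlated, and this passes to the limit. With time reversal and Lemma \ref{lemma:survival}(ii), we find that, on $H_s$,
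\[
\Pr(B_1\cap B_2\cap B_3|\F_s)\geq p_x(t-s)\,p^+_\eps(t-s)\,w_\eps\geq\tfrac14w_\eps^2\,g(t-s)^2\Pr(T\leq s|\F_s).
\]
Integrate over $H_s$, sum over the grid points, and use $\Pr(t\in\J_\eps)=w_\eps^2$. Because $g$ is nonincreasing, this gives
\[
4\geq\sum_sg(t-s)^2\Pr(H_s\cap\{T\leq s\})\geq\E\left[g(t-T)^2;\ T\leq t-a-\eta,\ \sup_{T\leq v\leq T+\eta}D(T,v)\leq\eps\right].
\]
Letting $\eta\downarrow0$, using right continuity at $T$, and then letting $a\downarrow0$ proves \eqref{eq:key}.

Finally, suppose that $h\equiv\Pr(T<\infty)>0$, and let $\nu$ be the distribution of $T$ given $T<\infty$. It is carried by $E$ and, by Lemma \ref{lemma:local}, has no atoms. Integrating \eqref{eq:key} against $\nu(dt)$ gives $\En_{g^2}(\nu)\leq8/h$. By Lemmas \ref{lemma:survival}(i) and \ref{lemma:energy}, $\En_k(\nu)\leq C/h$. So, $h\leq C\Cp(E)$.
\end{proof}

\subsection{Existence and Dimension}

We now return to $\I$ and drop Assumption \ref{ass:reg}.

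\begin{theorem}[{\bf Existence and Location}]
\label{th:existence}
Let $X$ be a L\'{e}vy process that is not compound Poisson.
\begin{enumerate}
\item[(i)] For nonempty compact $E\subset(0,\infty)$, $\Pr(\I\cap E\neq\emptyset)>0$ if and only if $\Cp(E)>0$.
\item[(ii)] If \eqref{eq:testrho} holds, then $\I$ is almost surely dense in $(0,\infty)$. Otherwise, $\I$ is almost surely empty.
\end{enumerate}
\end{theorem}
\begin{proof}
The set $E$ is a finite union of compact sets of diameter at most $1$, and it has positive capacity if and only if one of these sets has. By Lemma \ref{lemma:energy}, all capacities vanish if \eqref{eq:testrho} fails. If $k$ is bounded, all capacities are positive. So, if Assumption \ref{ass:reg} fails, both claims follow from Lemma \ref{lemma:irregular}.

Under Assumption \ref{ass:reg}, (i) follows from Theorem \ref{th:capacity}, Lemma \ref{lemma:local}, and stationarity. It implies the second claim in (ii). Suppose that \eqref{eq:testrho} holds, and let $K(\delta)\equiv\int_0^\delta k(t)dt$. The uniform distribution gives $\Cp([0,\delta])\geq\delta/[2K(\delta)]$. So, an open interval of length $\delta\leq1$ in $(0,\infty)$ meets $\I$ with probability at least $c\delta/K(\delta)$. Disjoint open intervals do so independently. Dividing an interval of length $\ell$ into $n$ equal parts shows that it misses $\I$ with probability at most $\exp[-c\ell/K(\ell/n)]$. This tends to $0$ as $n\rightarrow\infty$.
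\end{proof}

The size of $\I$ depends on the lower logarithmic average of $\rho$,
\[
\rho_*\equiv\liminf_{t\downarrow0}\frac{1}{\ln(1/t)}\int_t^1\rho(s)\frac{ds}{s}.
\]
We write $\dim$ for Hausdorff dimension, with $\dim\emptyset\equiv0$.

\begin{theorem}[{\bf Dimension}]
\label{th:dimension}
If $X$ is not compound Poisson, then $\dim\I=\max\{2\rho_*-1,0\}$ almost surely.
\end{theorem}
\begin{proof}
In the first case of Lemma \ref{lemma:irregular}, $\rho_*=1$ and $\I$ has full Lebesgue measure. In its second case, $\rho_*=0$ and $\I=\emptyset$. So, let Assumption \ref{ass:reg} hold. By \eqref{eq:k},
\begin{equation}
\label{eq:index}
\limsup_{t\downarrow0}\frac{\ln k(t)}{\ln(1/t)}=2-2\rho_*.
\end{equation}

Cover $[0,1]$ with at most $2/\delta$ closed intervals of length $\delta\leq1$, and let $N_\delta$ be the number of them that meet $\J$. Because $\Cp([0,\delta])\leq1/k(\delta)$, Theorem \ref{th:capacity} gives $\E[N_\delta]\leq C/[\delta k(\delta)]$. If $\gamma>\max\{2\rho_*-1,0\}$, then \eqref{eq:index} provides a sequence $\delta\downarrow0$ along which $\E[\delta^\gamma N_\delta]\rightarrow0$. By Fatou's lemma, $\dim(\J\cap[0,1])\leq\gamma$ almost surely. Stationarity and Lemma \ref{lemma:local} extend this bound to $\I$.

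Next, let $0<\gamma<2\rho_*-1$, so that $\int_0^1t^{-\gamma}k(t)dt<\infty$ by \eqref{eq:index}. Let $\nu_\eps$ be $w_\eps^{-2}$ times Lebesgue measure on $\J_\eps\cap[0,1]$. Its total mass has mean $1$. By \eqref{eq:twopoint}, the second moment of that mass and the mean of $\iint|t-s|^{-\gamma}\nu_\eps(ds)\nu_\eps(dt)$ are bounded uniformly in $\eps$. By the Paley--Zygmund and Markov inequalities, there are $b>0$ and $L<\infty$ such that, for each $\eps$, with probability at least $b$, the mass is at least $1/2$ and this energy is at most $L$. The mass is then also at most $\sqrt L$.

With probability at least $b$, this happens for infinitely many $\eps\in\{1,1/2,1/3,\ldots\}$. A weak limit point of the corresponding measures is nonzero, has finite energy by lower semicontinuity, and is carried by $\J$ by Lemma \ref{lemma:local}. A set that carries such a measure has dimension at least $\gamma$ \citep[Section 4.3]{mp}. So, $\dim(\I\cap(0,1))\geq\gamma$ with positive probability. The variables $\dim(\I\cap(n,n+1))$, $n\geq0$, are independent and identically distributed. Hence, $\dim\I\geq\gamma$ almost surely.
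\end{proof}

\section{The Characteristic Exponent}
\label{s:exponent}

Computing $\rho(t)$ from $\Psi$ requires a Fourier inversion for each $t$. However, $k$ involves only a logarithmic integral of $\rho$, and we only need this integral up to a bounded error. We show that, at that precision, it can be replaced by an integral of $\arg\Psi$.

Recall that $\lambda(q)\equiv\min\{\xi>0:|\Psi(\xi)|=q\}$. This is well defined and increasing in $q>0$, because $|\Psi|$ is continuous, even, and unbounded, with $\Psi(0)=0$. We approximate the sign function with the sine integral $S(x)\equiv(2/\pi)\int_0^xy^{-1}\sin y\,dy$, which satisfies
\begin{equation}
\label{eq:S}
|S(x)|\leq C\min\{|x|,1\}\qquad\text{and}\qquad|S(x)-\sgn x|\leq C/(1+|x|).
\end{equation}

\begin{lemma}[{\bf Frequency Truncation}]
\label{lemma:truncation}
For all $q>0$,
\[
\int_0^\infty\E\left|S\left(\lambda(q)X_s\right)-\mathbf{1}_{\{s>1/q\}}\sgn X_s\right|\frac{ds}{s}\leq C.
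\]
\end{lemma}
\begin{proof}
Replacing $X_s$ by $\lambda(q)X_{s/q}$, we can take $q=\lambda(q)=1$. Then, $|\Psi|\leq1$ on $[0,1]$ and $|\Psi(1)|=1$. First,
\[
c\,\E\left[\min\{X_s^2,1\}\right]\leq\int_0^1\E\left[1-\cos(\xi X_s)\right]d\xi\leq\int_0^1\left|1-\e^{-s\Psi(\xi)}\right|d\xi\leq s.
\]
By \eqref{eq:S}, $\E|S(X_s)|\leq C\sqrt s$. This bounds the integral over $s\leq1$.

For $s>1$, we use that $|\Psi|^{1/2}$ is even and subadditive \citep[Section 7]{bf}. Let $A_\delta\equiv\{\xi\in[-1,1]:|\Psi(\xi)|\leq\delta\}$. For each integer $j\in[0,1/(3\sqrt\delta)]$, choose $\xi_j\in[0,1]$ such that $|\Psi(\xi_j)|^{1/2}=3j\sqrt\delta$. On $\xi_j+A_\delta$, $|\Psi|^{1/2}$ is within $\sqrt\delta$ of $3j\sqrt\delta$. So, these translates are disjoint subsets of $[-1,2]$, and $A_\delta$ has Lebesgue measure at most $9\sqrt\delta$.

The function $f(x)\equiv\int_{-1}^1(1-|\xi|)\e^{\ii\xi x}d\xi=2(1-\cos x)/x^2$ is nonnegative and exceeds $1/2$ on $[-1,1]$. For $y\in\R$ and $R\geq1$, using $\Re\,\Psi\geq0$,
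\[
\int_0^\infty\e^{-s/R}\,\E\left[f(X_s-y)\right]ds\leq\int_{-1}^1\frac{d\xi}{|R^{-1}+\Psi(\xi)|}\leq\int_{-1}^1\min\left\{R,\frac{1}{|\Psi(\xi)|}\right\}d\xi\leq\int_0^R\frac{9\,dz}{\sqrt z}.
\]
Hence, $\int_0^R\Pr(|X_s-y|\leq1)ds\leq C\sqrt R$. Summing over the integers $y$ with $|y|\leq R$, and bounding the contribution of $|X_s|>R$ by $1$, gives
\[
\int_0^R\E\left[\frac{1}{1+|X_s|}\right]ds\leq C\sqrt R\,\ln(2+R)+1\leq CR^{3/4}.
\]
By \eqref{eq:S}, the range $2^j<s\leq2^{j+1}$ therefore contributes at most $C2^{-j/4}$ to the lemma's integral. Summing over $j\geq0$ completes the proof.
\end{proof}

\begin{theorem}[{\bf Explicit Kernel}]
\label{th:kernel}
Let $X$ be a L\'{e}vy process that is not compound Poisson, and let
\[
\Theta(q)\equiv\frac2\pi\int_{\lambda(1)}^{\lambda(q)}\arg\Psi(\xi)\frac{d\xi}{\xi}.
\]
Then, $k(1/q)\asymp q\exp[\Theta(q)]$ for all $q\geq1$.
\end{theorem}
\begin{proof}
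By the definition of $S$ and Fubini's theorem, for finite $R$,
\[
\int_0^R\E\left[S(\lambda(q)X_s)-S(\lambda(1)X_s)\right]\frac{ds}{s}=\frac2\pi\int_{\lambda(1)}^{\lambda(q)}\left[\int_0^R\Im\,\e^{-s\Psi(\xi)}\frac{ds}{s}\right]\frac{d\xi}{\xi}.
\]
With $\Psi(\xi)=a+\ii b$, the inner integral on the right equals $-\int_0^R\e^{-as}\sin(bs)ds/s$. It is bounded uniformly in $a\geq0$, $b$, and $R$, by the second mean value theorem. It converges to $-\arg(a+\ii b)$ as $R\rightarrow\infty$. So, the right hand side converges to $-\Theta(q)$. By Lemma \ref{lemma:truncation}, applied at $q$ and at $1$, the limit of the left hand side is within $C$ of
\[
\int_{1/q}^1\E[\sgn X_s]\frac{ds}{s}=\int_{1/q}^1\left[2\rho(s)-1\right]\frac{ds}{s}=\ln q-\ln k(1/q).
\]
Exponentiating gives the result.
\end{proof}

\noindent Substituting this in Theorem \ref{th:existence}(ii), and in Theorem \ref{th:dimension} through \eqref{eq:index}, gives our test.

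\begin{corollary}[{\bf Explicit Test}]
\label{cor:test}
A L\'{e}vy process that is not compound Poisson almost surely has a dense set of increase times if \eqref{eq:testPsi} holds, and almost surely has none otherwise. Almost surely,
\[
\dim\I=\max\left\{-\limsup_{q\rightarrow\infty}\frac{\Theta(q)}{\ln q},\,0\right\}.
\]
\end{corollary}

\section{Examples}
\label{s:examples}

We first check the tests against three known cases, and then apply them to a borderline family.

\paragraph{Strictly stable processes}
Here, $\rho$ is constant and $k(t)=t^{-2(1-\rho)}$ for $t\leq1$. So, there are increase times if and only if $\rho>1/2$ \citep{b94}. They then have dimension $2\rho-1$ \citep[see][]{marsalle}.

\paragraph{No positive jumps}
Suppose that $X$ has no positive jumps and is not monotone. Let $\psi(z)\equiv\ln\E[\exp(zX_1)]$, with right inverse $\Phi$. Then, $\Phi(q)/\Phi(1)=\exp\{\int_0^\infty(\e^{-t}-\e^{-qt})\rho(t)dt/t\}$ \citep[Chapter VII]{b96}. So, $k(1/q)\asymp[q\Phi(1)/\Phi(q)]^2$ for $q\geq1$, and \eqref{eq:testrho} reduces to $\int_1^\infty\Phi(q)^{-2}dq<\infty$. By Fubini's theorem, this is the condition $\int^\infty z^{-3}\psi(z)dz<\infty$ of \citet{b91}.

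\paragraph{Gaussian component}
If $\sigma>0$, then $|\arg\Psi(\xi)|\leq2|\Im\,\Psi(\xi)|/(\sigma\xi)^2$. The L\'{e}vy--Khintchine formula gives $\int_1^\infty\xi^{-3}|\Im\,\Psi(\xi)|d\xi<\infty$, because $\int_0^\infty\xi^{-3}|\xi x-\sin(\xi x)|d\xi\leq Cx^2$. So, $\Theta$ is bounded and there are no increase times, in agreement with \citet{b95}.

\paragraph{Nearly symmetric jumps}
Fix $\alpha\in(1,2)$. Let $\beta:(0,\infty)\rightarrow[-1,1]$ be measurable, vanish on $(1,\infty)$, and satisfy $\int_0^1|\beta(x)|^3dx/x<\infty$. Let $X$ have mean zero, no Gaussian component, and L\'{e}vy density $[1+\beta(|x|)\sgn x]\,|x|^{-1-\alpha}$. Write $\tau\equiv|\tan(\pi\alpha/2)|$.

\begin{corollary}[{\bf Critical Asymmetry}]
This process has increase times if and only if
\[
\int_0^1\exp\left\{\frac{2\tau}{\pi}\int_x^1\beta(y)\frac{dy}{y}\right\}\frac{dx}{x}<\infty.
\]
\end{corollary}
\begin{proof}
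For $\xi>0$, we have $\Re\,\Psi(\xi)=A\xi^\alpha$, with $A\equiv2\int_0^\infty(1-\cos y)y^{-1-\alpha}dy$, and
\[
\tan\arg\Psi(\xi)=\int_0^\infty\beta(y/\xi)b(y)\frac{dy}{y},\qquad b(y)\equiv\frac{2(y-\sin y)}{Ay^\alpha}.
\]
The exponent of a stable law without negative jumps gives $\int_0^\infty b(y)dy/y=\tau$. Also, $\int_0^\infty|\ln y|\,b(y)dy/y<\infty$. By Young's convolution inequality, $\tan\arg\Psi\in L^3(d\xi/\xi)$. Because $|z-\arctan z|\leq|z|^3/3$, replacing $\arg\Psi$ by its tangent changes $\Theta$ by a bounded amount. For $z\geq1$, $\int_1^z\beta(y/\xi)d\xi/\xi$ is within $2|\ln y|$ of $\int_{1/z}^1\beta(x)dx/x$. Finally, $|\Psi(\xi)|/\xi^\alpha$ is bounded away from zero and infinity, and therefore so is $\lambda(q)/q^{1/\alpha}$. It follows that $\Theta(q)-(2\tau/\pi)\int_{q^{-1/\alpha}}^1\beta(x)dx/x$ is bounded. Now apply Corollary \ref{cor:test}.
\end{proof}

\noindent For example, let $\beta(x)=-\kappa/\ln(1/x)$ for small $x$, with $\kappa>0$. Then, $X$ has increase times if and only if $\kappa>\pi/(2\tau)$. If it does, they are dense and have dimension zero. For every $\kappa$, $t^{-1/\alpha}X_t$ converges in distribution to the same symmetric stable law as $t\downarrow0$. So, the small-time limit of a process does not determine whether it increases.

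\section{Conclusion}
\label{s:concl}

A single kernel determines whether a real L\'{e}vy process has increase times, which compact sets they can meet, and their Hausdorff dimension. It can be computed exactly from the positivity probabilities and, up to absolute constants, from the modulus and argument of the characteristic exponent. Neither computation requires the distribution of the supremum or the infimum.

We have not determined an exact Hausdorff measure function for the increase times, which would be informative in borderline cases like the last example. Nor have we characterized the sets of levels at which increase can occur.

\end{document}
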